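\documentclass[reqno]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}{Question}
\newtheorem{assu}{Assumption}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ham}{Ham}

\title{Lagrangian intersections beyond Floer homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Whitney trick fails for exact Lagrangians of every dimension $n\geq3$. For each $k$, we construct two closed connected exact Lagrangians in a Weinstein $2n$-manifold, both spheres when $n$ is odd, whose Floer flow category consists of $k$ cancelling pairs. They can be disjoined by a smooth isotopy, and by a Hamiltonian isotopy after one stabilization. Nevertheless, their minimal number of (possibly degenerate) intersection points under Hamiltonian isotopy is exactly $2k$. For $n=3$, the pair has a framed brane structure and its Floer homotopy type is contractible. The obstruction is a count of holomorphic pairs of pants with moving boundary conditions.
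\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $L_0$ and $L_1$ be closed exact Lagrangians in a Liouville $2n$-manifold $(M,\omega=d\lambda)$. Blakey \cite{Bla24} begins by asking for the value of
\begin{equation}
I(L_0,L_1)\equiv\min\big\{\abs{L_0\cap\phi(L_1)}:\phi\in\Ham_c(M)\big\},
\end{equation}
where no transversality is required. The lower bounds in that article, like those before it, are extracted from moduli spaces of holomorphic strips. This raises the following question.

\begin{ques}\label{ques:main}
Do the moduli spaces of Floer strips determine $I(L_0,L_1)$? In particular, suppose the intersection points come in pairs, each pair is joined by a single regular strip, and there are no other strips. Must $I(L_0,L_1)$ vanish?
\end{ques}

The second part asks for a Hamiltonian version of the Whitney trick, whose smooth version is available for $n\geq3$. We answer both parts in the negative for every $n\geq3$. In our examples the strips are embedded Whitney disks and all intersection points can be removed smoothly, yet no Hamiltonian isotopy lowers their number at all.

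We first recall some earlier work. For a relatively exact Lagrangian and its Hamiltonian image, Floer \cite{Flo88} bounded the number of transverse intersections by the sum of the mod 2 Betti numbers, and Hofer \cite{Hof88} and Floer \cite{Flo89} bounded the number of degenerate ones by the cup-length. Higher-dimensional moduli spaces of strips carry more information \cite{BC07,CJS95}. They form a flow category and, given a framed brane structure, a spectrum called the Floer homotopy type \cite{AB24,Lar21}. Hirschi-Porcelli \cite{HP22}, Blakey \cite{Bla24}, and Blakey-Bonciocat \cite{BB25} used such refinements to improve the degenerate bounds.

There is some evidence that strips account for everything. For matching spheres in $A_m$ Milnor fibers, Khovanov-Seidel \cite{KS02} showed that the rank of Floer cohomology computes the geometric intersection number of the underlying arcs. Moreover, several forms of the Arnol'd conjecture which predict more than Floer theory gives have recently been disproved \cite{BK26,Gon26,Jia26,Ope26}.

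Stabilization gives a way to test whether an intersection is forced by strips. Entov-Polterovich \cite[Section 1.7.1]{EP09} state the empirical principle that non-displaceability proved by Floer homology persists after multiplying by the 0-section $S^1\subset T^*S^1$. The closest earlier result to ours is due to Mak-Smith \cite{MS21}. They found non-displaceable links of two displaceable tori in $S^2\times S^2$, using holomorphic annuli and the orbifold Floer theory of the symmetric square; these links become displaceable when the second sphere is large. Their Lagrangians are not exact, and their obstruction rests on an inequality between symplectic areas. Families of annuli also appear in the work of Seidel \cite{Sei14} and Tonkonog-Vianna \cite{TV15}. We know of no earlier negative answer to Question \ref{ques:main} for exact Lagrangians of dimension at least 3.

\subsection{Three curves on a pair of pants}
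The source of our examples can be seen in dimension 2. Let $\Sigma$ be a Liouville surface of genus 0 with three ends, and let $\gamma_1,\gamma_2,\gamma_3$ be exact simple closed curves around these ends, with $\gamma_1\cap\gamma_2=\emptyset$. A Hamiltonian isotopy can push $\gamma_3$ off $\gamma_1$, by letting it bulge into the second end. Likewise, it can push $\gamma_3$ off $\gamma_2$. It cannot do both at once: three disjoint such curves bound a pair of pants, whose area would vanish by Stokes' theorem.

We will replace this area argument by a count of holomorphic curves. The count makes sense in all dimensions and survives when the fundamental groups of the Lagrangians are killed.

\subsection{Main results}
\begin{assu}\label{assu:main}
We consider the following data.
\begin{enumerate}
\item $Q_0$ and $Q_1$ are closed connected manifolds of dimension $n\geq3$.
\item If $n$ is even, then $\chi(Q_0)$ is even and $Q_1$ is non-orientable.
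\end{enumerate}
\end{assu}

For example, $(Q_0,Q_1)$ can be $(S^n,S^n)$ for $n$ odd, and $(S^n,\bbR P^n)$ for $n$ even.

\begin{thm}\label{thm:main}
Suppose Assumption \ref{assu:main}, and let $k\geq1$. There is a Weinstein $2n$-manifold $M$ containing exact Lagrangians $L_0\cong Q_0$ and $L_1\cong Q_1$ with the following properties.
\begin{enumerate}
\item $L_0$ and $L_1$ meet transversely in $2k$ points $x_1,y_1,\ldots,x_k,y_k$. For some regular almost complex structure there is, up to translation, exactly one Floer strip from $x_j$ to $y_j$ for each $j$, and there is no other non-constant strip of any index.
\item $L_1$ can be displaced from $L_0$ by a smooth isotopy.
\item $L_1\times S^1$ can be displaced from $L_0\times S^1$ by a Hamiltonian isotopy of $M\times T^*S^1$.
\item $I(L_0,L_1)=2k$.
\end{enumerate}
\end{thm}

By part (1), the Floer complex with any system of local coefficients is a sum of elementary acyclic complexes. In the setting of \cite{Bla24}, we obtain the following.

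\begin{cor}\label{cor:framed}
For every $k$, there is a pair of Lagrangian 3-spheres in a Weinstein 6-manifold which admits a framed brane structure, has contractible Floer homotopy type for every such structure, and satisfies $I(L_0,L_1)=2k$.
\end{cor}

The manifold in Theorem \ref{thm:main} is not simply connected. It can be made so if one of the two Lagrangians is allowed to have two components.

\begin{thm}\label{thm:link}
For every $n\geq3$, there is a simply connected Weinstein $2n$-manifold containing disjoint Lagrangian spheres $K_1,K_2$ and an exact Lagrangian $K_3$, diffeomorphic to $S^n$ for $n$ odd and to $\bbR P^n$ for $n$ even, such that
\begin{equation}
I(K_1,K_3)=I(K_2,K_3)=0\quad\text{and}\quad I(K_1\cup K_2,K_3)=2.
\end{equation}
\end{thm}

\begin{rem}
Pairs of pants of Maslov index $\mu$ form a moduli space of expected dimension $\mu+3-n$, and we use a class with $\mu=n-3$. This explains why our obstruction disappears under stabilization and why we need a non-orientable Lagrangian when $n$ is even. It also means that our examples are graded only for $n=3$. We do not know the answer to Question \ref{ques:main} for graded pairs with $n\geq4$, or for two spheres in a simply connected manifold.
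\end{rem}

Here is an outline of the proof. Suppose $K_1$ and $K_2$ are disjoint and each can be displaced from $K_3$. We count holomorphic pairs of pants, over all conformal structures, with one boundary circle on each $K_i$. Whenever a long neck forms between the circles on $K_i$ and $K_3$, we move $K_i$ to its displaced position along that neck. This makes the moduli space compact and gives a number $\nu\in\bbZ/2$. In Section \ref{sec:obstruction}, we show under a homological hypothesis that $\nu=0$ if $I(K_1\cup K_2,K_3)\leq1$. In Section \ref{sec:surface}, we show $\nu=1$ for the three curves above. In Section \ref{sec:bundle}, we raise the dimension without changing $\nu$ by passing to a flat vector bundle over $\Sigma$. In Section \ref{sec:proofs}, we close up the Lagrangians and pass from triples to pairs by means of a covering space.

Several ingredients have known origins. Emptying a moduli space by a long displacing neck goes back to Chekanov \cite{Che98} and Oh \cite{Oh97}. Our flat bundle realizes equality in Milnor's inequality \cite{Mil58}, in a version with boundary. Part (3) of Theorem \ref{thm:main} adapts Polterovich's suspension argument, cf. \cite[Example 6.3.C]{Pol01} and \cite[Lemma 1.11]{MS21}. The choice of pairs of pants was suggested by the two-loop term of Chern-Simons perturbation theory, in its Morse-theoretic form \cite{Fuk96}.

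\section{Holomorphic pairs of pants}
\subsection{Background geometry}\label{subsec:background}
A Liouville manifold is the completion of a Liouville domain. We call it Weinstein if it is exact symplectomorphic to the completion of a Weinstein domain. Hamiltonians have compact support. Almost complex structures are compatible with $\omega$ and of contact type at infinity, and lengths are measured in the associated metric. By the maximum principle, compact curves with boundary in a given compact set stay in a fixed compact set.

The symbol $\sqcup$ denotes the abstract disjoint union, even for submanifolds which intersect. For a map $A\to M$, we write $H_*(M,A)$ for the homology of the mapping cylinder relative to $A$. We fix a smooth non-decreasing function $\vartheta$ which equals 0 on $(-\infty,0]$ and 1 on $[1,\infty)$.

We use Gromov compactness, transversality via inhomogeneous terms, and the index formula $n\chi+\mu$ for a fixed domain, cf. \cite{Gro85,Liu02,MS12}. We also use one gluing theorem, stated in Subsection \ref{subsec:compactness}, and the following two estimates.
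\begin{itemize}
\item\emph{Length-area.} A holomorphic map of area at most $A$ defined on $[0,a]\times[0,1]$ sends some segment $\{s\}\times[0,1]$ to a path of length at most $\sqrt{A/a}$. This follows from the Cauchy-Schwarz inequality.
\item\emph{Monotonicity} \cite[Sections 4.3 and 4.7]{Sik94}. Consider an almost Hermitian manifold and a (possibly empty) half-dimensional totally real submanifold, both of bounded geometry. There are $c,\epsilon_0>0$, depending only on the bounds, with the following property. Suppose a non-constant compact connected curve passes through the center of a ball of radius $\epsilon\leq\epsilon_0$, and its boundary meets the ball only in the submanifold. Then its area in the ball is at least $c\epsilon^2$.\footnote{The totally real case reduces to the Lagrangian one, since in a small ball the submanifold is Lagrangian for a taming form.}
\end{itemize}

\begin{lem}\label{lem:small}
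Let $Y\subset M$ be a finite union of closed exact Lagrangians whose primitives of $\lambda$ fit together to a continuous function on $Y$. For every $\epsilon>0$ there is $\epsilon'\in(0,\epsilon)$ with the following property. Let $u:S\to M$ be a compact connected holomorphic curve, with piecewise smooth boundary, in a fixed compact set. Suppose each piece of $\partial S$ maps into one of the Lagrangians, except for at most two arcs or circles, called \emph{cuts}, whose images have length at most $\epsilon'$. Then $u(S)$ lies within $\epsilon$ of $u(\partial S)$.

In particular, if $Y$ is the union of two disjoint closed sets $Y'$ and $Y''$ and $\epsilon'$ is small enough, then $u(S)$ cannot meet both. The constants are uniform in compact families.
\end{lem}

\begin{proof}
By Stokes' theorem, the area of $u$ is the integral of $\lambda$ over the cuts, plus the differences of the primitive at their endpoints. This tends to 0 with $\epsilon'$, so the first claim follows from monotonicity. For the second, let $c=\dist(Y',Y'')$ and take $\epsilon<c/10$. If $u(S)$ met both sets, then $\dist(\cdot,Y')$ would take every value in $[0,c]$ on $u(S)$. By the first claim, the values it takes in $[0,c]$ have measure at most $8\epsilon$.
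\end{proof}

\subsection{Domains}
Let $\Delta$ be the closed unit disk, with the hyperbolic metric on its interior. Fix
\begin{equation}
p=(r_1,r_2,d)\in[0,\infty)^2\times(0,\infty).
\end{equation}
Let $q_1<0<q_2$ be the real points at distance $d/2$ from the origin. Let $B_i$ be the closed hyperbolic disk of radius $r_i$, centered on the real axis, whose point nearest to the origin is $q_i$. We define
\begin{equation}
P_p\equiv\Delta-\operatorname{int}(B_1\cup B_2),\qquad\partial_1\equiv\partial B_1,\quad\partial_2\equiv\partial B_2,\quad\partial_3\equiv\partial\Delta.
\end{equation}
If $r_i=0$, then $\partial_i$ is the interior point $q_i$. By the classical uniformization by circle domains, each pair of pants with labeled boundary is isomorphic to a unique $P_p$ by a unique map, and $p\in(0,\infty)^3$ is a coordinate system on Teichm\"uller space.

On $\partial_i$, $i\in\{1,2\}$, we denote by $t\in[0,2r_i]$ the hyperbolic distance to $q_i$. A \emph{radial arc} is a geodesic ray which leaves $\partial_i$ orthogonally and ends on $\partial_3$.

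\begin{lem}\label{lem:cuts}
Let $A,\epsilon>0$. If $T$ and $D$ are large enough and $\delta$ is small enough, then the following hold for every holomorphic map $u$ on $P_p$ of area at most $A$.
\begin{enumerate}
\item Suppose $r_i\geq T$. Then each of the upper and lower halves of $P_p$ contains a radial arc starting in $\{3\leq t\leq T\}\subset\partial_i$, and one starting in $\{t\geq T+1\}\subset\partial_i$, whose images have length at most $\epsilon$.
\item Suppose $d\geq D$. Then some geodesic which crosses the segment $(q_1,q_2)$ orthogonally has image of length at most $\epsilon$.
\item Suppose $d\leq\delta$. Then there is a Euclidean circle $\{\abs\zeta=s\}$, transverse to $\partial P_p$ and with $\abs{q_i}<s<1/4$, whose intersection with $P_p$ has image of total length at most $\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), consider the radial arc at angle $\alpha\in[0,\pi]$ from $q_i$, as seen from the center of $B_i$. The other disk lies beyond the geodesic tangent to $B_i$ at $q_i$. The arc crosses this geodesic only if $\cos\alpha>\tanh r_i$, and then
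\begin{equation}
\sinh(t/2)=\sinh r_i\,\sin(\alpha/2)\leq\sinh r_i\,\sin\alpha<1.
\end{equation}
Hence the radial arcs with $t\geq2$ lie in $P_p$. The radial arcs in a sector of angle $\alpha_0$ form a conformal rectangle with side ratio $\alpha_0/\log\coth(r_i/2)\geq\alpha_0\sinh r_i$. The last quantity is the hyperbolic length of the corresponding part of $\partial_i$, which is at least $T-3$ for each of the four sectors in question. Now apply the length-area estimate.

For (2), the geodesics form a conformal rectangle with side ratio $d/\pi$. For (3), let $\ell(s)$ be the length in question. The Cauchy-Schwarz inequality gives $\int_\delta^{1/4}\ell(s)^2\,ds/s\leq2\pi A$, which suffices.
\end{proof}

In part (3), the circle meets $P_p$ in a circle or in at most two arcs. The part of $P_p$ inside it is connected, contains $q_1$ and $q_2$, and meets $\partial_i$ only where $t\leq2$.

\section{An obstruction to displacement}\label{sec:obstruction}
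\subsection{Boundary conditions}
Throughout this section, we fix a Liouville $2n$-manifold $M$, an almost complex structure $J$, and the following data.
\begin{itemize}
\item Closed connected exact Lagrangians $K_1,K_2,K_3$ with $K_1\cap K_2=\emptyset$.
\item For $i\in\{1,2\}$, a Hamiltonian isotopy $\{\Phi_{i,a}\}_{a\in[0,1]}$, equal to the identity for $a$ near 0, such that $\Phi_{i,1}(K_i)\cap K_3=\emptyset$.
\item A non-zero class $\beta\in H_2(M,K_1\sqcup K_2\sqcup K_3;\bbZ)$ of Maslov index $n-3$.
\end{itemize}
Let $\{\psi_a\}_{a\in[0,1]}$ be one more Hamiltonian isotopy, equal to the identity for $a$ near 0, which will be specified later. We put $\Phi_{i,a}\equiv\psi_{-a}$ for $a\in[-1,0]$, and
\begin{equation}
K_i^a\equiv\Phi_{i,a}(K_i),\qquad a\in[-1,1].
\end{equation}
Thus $K_1^a\cap K_2^a=\emptyset$ for $a\leq0$. We say that $a\in\{-1,1\}$ \emph{separates} $K_i$ if $K_i^a\cap K_3=\emptyset$. In particular, 1 separates both $K_1$ and $K_2$.

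Let $T\geq3$. A \emph{profile} for $\partial_i$ is a triple $(x_i,y_i,z_i)\in[-1,1]^3$. It determines the function
\begin{equation}
b_i\equiv x_i+(y_i-x_i)\vartheta(t-2)+(z_i-y_i)\vartheta(t-T)
\end{equation}
on $\partial_i$, which equals $x_i$ for $t\leq2$, equals $y_i$ for $3\leq t\leq T$, and equals $z_i$ for $t\geq T+1$.

\begin{defin}
Given $p$ and two profiles, a \emph{solution} is a $J$-holomorphic map $u:P_p\to M$ in the class $\beta$ such that
\begin{equation}\label{eq:boundary}
u(\partial_3)\subset K_3\quad\text{and}\quad u(\zeta)\in K_i^{b_i(\zeta)}\;\text{ for }\zeta\in\partial_i,\;i\in\{1,2\}.
\end{equation}
If $r_i=0$, an \emph{$i$-free solution} is defined in the same way, but with no condition on $u(q_i)$.
\end{defin}

The class of $u$ is defined by using the isotopies to move its boundary back to the $K_i$. For an $i$-free solution, we take the image of its class relative to the other two Lagrangians. Note that a solution with $r_i=0$ is in particular an $i$-free solution.

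The pullback of $\lambda$ under $(a,w)\mapsto\Phi_{i,a}(w)$, $w\in K_i$, is the sum of an exact form and $\pm H_{i,a}\,da$, where $H_{i,a}$ generates $\Phi_{i,a}$. The total variation of $b_i$ is at most 8. By Stokes' theorem, every solution or free solution satisfies
\begin{equation}\label{eq:energy}
\int u^*\omega=\pm\sum_{i=1}^2\int_{\partial_i}H_{i,b_i}(u)\,db_i\leq16\max_{i,a}\lVert H_{i,a}\rVert_{C^0}.
\end{equation}
This bound is independent of $p$, $T$, and the profiles.

\subsection{Compactness}\label{subsec:compactness}
\begin{lem}\label{lem:empty}
If $T$ and $D$ are large enough and $\delta$ is small enough, then there are no solutions in the following cases.
\begin{enumerate}
\item Both $b_1$ and $b_2$ are constant. (This holds whenever $r_1,r_2\leq1$.)
\item For some $i$, we have $r_i\geq T$, and $y_i$ or $z_i$ separates $K_i$.
\item We have $d\geq D$ and, for some $i$, $x_i=y_i=z_i$ separates $K_i$.
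\item We have $d\leq\delta$ and $x_1=x_2\leq0$.
\end{enumerate}
In cases (1) and (2), there are no free solutions either.
\end{lem}

\begin{proof}
In case (1), the map is constant by \eqref{eq:energy}, contradicting $\beta\neq0$. In case (2), Lemma \ref{lem:cuts}(1) gives an arbitrarily short path between two disjoint compact sets. In case (3), cut along the geodesic of Lemma \ref{lem:cuts}(2), and apply Lemma \ref{lem:small} to the part containing $\partial_i$, with $Y'=K_i^{x_i}$ and $Y''=K_3$. In case (4), cut along the circle of Lemma \ref{lem:cuts}(3), and apply Lemma \ref{lem:small} to the inner part, with $Y'=K_1^{x_1}$ and $Y''=K_2^{x_1}$.
\end{proof}

Now let $p$ range over a box $[0,T]^2\times[\delta,D]$, and let the profiles depend smoothly on $p$ and on a further compact parameter. Every sphere bubble, and every disk bubble on a single exact Lagrangian, is constant. When $r_i\to0$, the boundary condition on $\partial_i$ is the single Lagrangian $K_i^{x_i}$, and the domain develops a disk attached at the interior node $q_i$. The limit map is constant on this disk too, so the limit is a solution with $r_i=0$. By Gromov compactness, the space of solutions over the box is therefore compact. So are the spaces of free solutions.

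Conversely, we use the standard gluing theorem at an interior node in the following form. \emph{Suppose that, as the parameters other than $r_i$ vary, the solutions with $r_i=0$ are finite in number and regular. Then, for each small $r_i>0$, the solutions are regular and are in bijection with those for $r_i=0$.} Here regularity includes transversality of the point condition at $q_i$, and the other component is a constant disk, which is always regular. See \cite[Chapter 10]{MS12} for the analysis, and \cite{Liu02} (nodes of type E) or \cite{ES19} (elliptic nodes) for this particular degeneration. The same statements hold after adding to the equation a small inhomogeneous term supported near $0\in P_p$.

\subsection{The count}
The \emph{standard profiles} are
\begin{equation}
(x_i,y_i,z_i)=\big(\vartheta(d-1),1,1\big),\qquad i\in\{1,2\}.
\end{equation}
The resulting boundary conditions depend on neither $T$ nor $\psi$.

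\begin{assu}\label{assu:free}
There are no free solutions for the standard profiles.
\end{assu}

Suppose Assumption \ref{assu:free}. By Lemma \ref{lem:empty} and the discussion following it, the space of pairs $(p,u)$, with $p\in(0,\infty)^3$ and $u$ a solution for the standard profiles, is compact. It is the zero set of a Fredholm section of index
\begin{equation}
n\chi(P_p)+\mu(\beta)+3=0.
\end{equation}
We define $\nu\in\bbZ/2$ to be the degree of this section, i.e., the number modulo 2 of nearby zeros after a small generic perturbation.

\begin{thm}\label{thm:obstruction}
Let $n\geq3$. Suppose Assumption \ref{assu:free} and the following.
\begin{enumerate}
\item The map $H_{n-1}(K_1\sqcup K_2\sqcup K_3;\bbZ/2)\to H_{n-1}(M;\bbZ/2)$ is injective.
\item $K_1$ and $K_2$ have intersection number zero with every class in $H_n(M;\bbZ/2)$.
\end{enumerate}
If $\nu=1$, then $I(K_1\cup K_2,K_3)\geq2$.
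\end{thm}

\begin{proof}
Suppose there is a Hamiltonian isotopy $\psi$ such that $\psi_1(K_1\cup K_2)$ meets $K_3$ in at most one point. We will show $\nu=0$. The setup is symmetric in the indices 1 and 2, so we may assume $K_1^{-1}\cap K_3=\emptyset$. Put
\begin{equation}
Y_1\equiv K_2^{-1}\cup K_3,\qquad Y_2\equiv K_1^{-1}\sqcup\psi_1\big((\Phi_{2,1})^{-1}(K_3)\big).
\end{equation}
The image of $Y_i$ in $M$ is disjoint from $K_i^{-1}$. The space $Y_1$ is a disjoint union or a one-point union, so $\lambda$ has a continuous primitive on it. We proceed in four steps.

\emph{Step 1: a path of profiles.} Consider a smooth path, with parameter $\tau\in[0,1]$, of vectors
\begin{equation}
(e,w_1,y_1,z_1,w_2,y_2,z_2)
\end{equation}
starting at $(0,1,1,1,1,1,1)$. It has seven stages; in stage $j$, the $j$-th coordinate decreases to $-1$ and the others are fixed. We define profiles by setting
\begin{equation}
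x_i\equiv\big(1-\vartheta(d-1)\big)e+\vartheta(d-1)w_i.
\end{equation}
These are the standard profiles at $\tau=0$, and they are identically $-1$ at $\tau=1$. They have the following properties.
\begin{enumerate}
\item[(a)] If $d\leq1$, then $x_1=x_2=e\leq0$.
\item[(b)] If $d\geq2$, then $x_2=y_2=z_2=1$ in stages 1--4, and $x_1=y_1=z_1=-1$ in stages 5--7.
\item[(c)] At all times, $z_1=1$ or $y_1=-1$. In stages 1--6, $z_2=1$.
\end{enumerate}
We work over the box
\begin{equation}\label{eq:box}
(r_1,r_2,d,\tau)\in[0,T]^2\times[\delta,D]\times[0,1],
\end{equation}
where $T$ is chosen first, and $\delta$ and $D$ afterwards.

\emph{Step 2: the faces without solutions.} By Lemma \ref{lem:empty} and (a)--(c), there are no solutions on the faces $\tau=1$, $d=\delta$, $d=D$, and $r_1=T$, or where $r_1,r_2\leq1$. There are also none on the face $r_2=T$ in stages 1--6.

Consider the face $r_2=T$ in stage 7, where every entry of the profiles other than $z_2$ is $-1$. Lemma \ref{lem:cuts}(1) gives two radial arcs with short images, one in each half of $P_p$, starting in $\{3\leq t\leq T\}\subset\partial_2$. They cut off a connected piece containing $q_2$ and $\partial_1$, on which the boundary conditions are the fixed Lagrangians $K_1^{-1}$, $K_2^{-1}$, and $K_3$. Apply Lemma \ref{lem:small} with $Y'=K_1^{-1}$ and $Y''=Y_1$. For $T$ large, its second claim excludes solutions. Its first claim shows that, for a 1-free solution on this face, $u(q_1)$ is as close to $Y_1$ as we wish.

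\emph{Step 3: the free solutions.} Let $\calZ_i$ be the compact space of $i$-free solutions over the face $r_i=0$ of \eqref{eq:box}. Its expected dimension is $\mu(\beta)+3=n$. Define
\begin{equation}
\ev_i:\calZ_i\to M,\qquad\ev_i\equiv\psi_1\big((\Phi_{i,x_i})^{-1}(u(q_i))\big).
\end{equation}
The solutions with $r_i=0$ are exactly the points which $\ev_i$ sends to $K_i^{-1}$. We claim that $\ev_i$ maps the part of $\calZ_i$ over the boundary of the face close to $Y_i$.

Let $\{i,j\}=\{1,2\}$. There are no $i$-free solutions with $\tau=0$, by Assumption \ref{assu:free}. By Lemma \ref{lem:empty}, there are none with $\tau=1$ or $r_j\leq1$. Those with $r_j=T$ can only occur for $i=1$ in stage 7, and they were treated in Step 2.

It remains to consider $d=\delta$ and $d=D$. Move the center of $B_j$ to the origin by a hyperbolic translation. The domain is then an annulus depending only on $r_j\in[1,T]$, and the boundary conditions lie in a compact family. Since there is no bubbling, the free solutions satisfy a $C^1$ bound independent of $d$. In these coordinates, $q_i$ tends uniformly to $q_j$ as $d\to0$, and to $\partial_3$ as $d\to\infty$.
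\begin{itemize}
\item For $d=\delta$ small, $u(q_i)$ is close to $u(q_j)\in K_j^e$. Since $x_i=e$, the point $\ev_i$ is close to $K_j^{-1}$.
\item For $d=D$ large, $u(q_i)$ is close to $K_3$. By (b) and Lemma \ref{lem:empty}(1), 1-free solutions occur only in stages 5--7, where $x_1=-1$. Hence $\ev_1$ is close to $K_3$. Similarly, 2-free solutions occur only in stages 1--4, where $x_2=1$. Hence $\ev_2$ is close to the second component of $Y_2$.
\end{itemize}
This proves the claim. Note that, for $i=2$, the two parts $d=\delta$ and $d=D$ are disjoint, and each lies near its own component of $Y_2$.

\emph{Step 4: counting.} Add a small generic inhomogeneous term to the equation, depending on the parameters and supported in a small disk around $0\in P_p$. By compactness, the conclusions of Steps 2 and 3 persist. Each $\calZ_i$ is now a compact $n$-manifold with corners, and $\ev_i$ is transverse to $K_i^{-1}$. Let $m_i$ be the number of points it sends to $K_i^{-1}$. For small $\epsilon>0$, the solutions with $r_1,r_2\geq\epsilon$ form a compact 1-manifold. By Step 2, its boundary lies over $\tau=0$, $r_1=\epsilon$, and $r_2=\epsilon$. The gluing theorem gives
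\begin{equation}
\nu+m_1+m_2=0\pmod2.
\end{equation}

By Step 3, after a small homotopy of $\ev_i$ near $\partial\calZ_i$ which avoids $K_i^{-1}$, its restriction to $\partial\calZ_i$ factors through $Y_i$. (The space $Y_1$ is a finite complex, hence a neighborhood retract.) The resulting class in
\begin{equation}
H_{n-1}(Y_i;\bbZ/2)\cong H_{n-1}(K_j\sqcup K_3;\bbZ/2)
\end{equation}
bounds $\calZ_i$ in $M$, so it vanishes by hypothesis (1). We may therefore close up $\calZ_i$ to a mod 2 cycle by adding a chain in $Y_i$. This chain misses $K_i^{-1}$, so $m_i$ is the intersection number of a cycle with $K_i^{-1}$. By hypothesis (2), $m_i$ is even. Hence $\nu=0$.
\end{proof}

\section{The two-dimensional model}\label{sec:surface}
\subsection{The curves}
Take two copies of $D^*S^1$, with coordinates $(\theta,\xi)$ and Liouville form $\xi\,d\theta$. Join them by a Weinstein 1-handle, and let $(\Sigma,\lambda_\Sigma)$ be the completion. It has genus 0 and three ends. The 0-sections $\gamma_1$ and $\gamma_2$ encircle two of the ends. Choose arcs $I_i\subset\gamma_i$ away from the feet of the handle, and call the sets $T^*I_i\subset\Sigma$ the \emph{bands}. The bands are invariant under the Liouville flow, and their complement is contractible. We fix a complex structure on $\Sigma$ which is of contact type and invariant under the Liouville flow at infinity.

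Let $\gamma$ be the boundary component facing the third end of a thin neighborhood of the skeleton. We may assume that it crosses each band once, along a segment $\{\xi=\text{const}\}$. Together with $\gamma_1$ and $\gamma_2$, it bounds a pair of pants of some area $a_0$. Push a finger of $\gamma$ across $\gamma_2$, away from the bands, until it has swept out area $a_0$. The resulting simple closed curve $\gamma_3$ is exact by Stokes' theorem. It misses $\gamma_1$, and it meets $\gamma_2$ transversely in two points, which are the corners of an embedded bigon.

Using a finger across $\gamma_1$ instead gives an exact curve $\gamma_3'$ which misses $\gamma_2$. Retracting one finger while extending the other is an isotopy through exact embedded curves, so $\gamma_3$ and $\gamma_3'$ are Hamiltonian isotopic. Hence there is a Hamiltonian isotopy $\varphi_a$ of $\Sigma$, equal to the identity for $a$ near 0, with
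\begin{equation}
\varphi_1(\gamma_2)\cap\gamma_3=\emptyset.
\end{equation}

Let $A_i\subset\Sigma$ be the closed half-cylinder bounded by $\gamma_i$. Two such half-cylinders around different ends are disjoint as soon as their boundaries are. Thus
\begin{equation}\label{eq:ends}
A_1\cap A_2=A_1\cap A_3=\varphi_1(A_2)\cap A_3=\emptyset.
\end{equation}
Choose isotopies $\gamma_{i,s}\subset A_i$, $s\in[0,1]$, from $\gamma_i$ to curves far out in the ends, beyond the support of $\varphi$. These isotopies are not exact. The curves $\gamma_{i,1}$ bound a compact pair of pants $P_*$, whose class $\beta_\Sigma$ generates
\begin{equation}
H_2(\Sigma,\gamma_1\sqcup\gamma_2\sqcup\gamma_3;\bbZ)\cong\bbZ.
\end{equation}
Its Maslov index is $2\chi(P_*)=-2$, which is $n-3$ for $n=1$.

\subsection{Computing the count}
\begin{prop}\label{prop:surface}
For the curves $\gamma_i$, the isotopies $\Phi_{1,a}=\mathrm{Id}$ and $\Phi_{2,a}=\varphi_a$, and the class $\beta_\Sigma$, Assumption \ref{assu:free} holds and $\nu=1$.
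\end{prop}

\begin{proof}
Any two of the classes $[\gamma_i]$ form a basis of $H_1(\Sigma;\bbZ)$. Hence $H_2(\Sigma,\gamma_j\sqcup\gamma_3)=0$, and there are no free solutions.

Now replace $\gamma_i$ by $\gamma_{i,s}$, keeping the isotopies $\Phi_{i,a}$ and the standard profiles. The area formula \eqref{eq:energy} acquires the bounded extra term $\sum_i\int_{\gamma_{i,s}}\lambda_\Sigma$. There are no bubbles, since the curves are essential. We claim that, for all solutions and all $s$, the parameter $p$ stays in a compact subset of $(0,\infty)^3$. We use Lemma \ref{lem:cuts}.
\begin{itemize}
\item If $r_i$ is large, there is a short path from $\Phi_{i,1}(\gamma_{i,s})$ to $\gamma_{3,s}$. This contradicts \eqref{eq:ends}.
\item If $d$ is large, a short arc with ends on $\gamma_{3,s}$ separates $\partial_1$ from $\partial_2$. It is homotopic into $\gamma_{3,s}$, so $[\gamma_1]$ is a multiple of $[\gamma_3]$, which is false.
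\item If $d$ is small, consider the circle of Lemma \ref{lem:cuts}(3). It cannot meet both $\partial_1$ and $\partial_2$, since $A_1\cap A_2=\emptyset$. If it meets just one, then one of $[\gamma_1],[\gamma_2]$ is a multiple of the other. If it meets neither, then $[\gamma_1]+[\gamma_2]=0$. Both are false.
\item If $d$ is bounded below and $r_i$ is small, the length-area estimate gives a short loop homotopic to $\gamma_i$, which is impossible.
\end{itemize}
This proves the claim, so the degree is independent of $s$.

For $s=1$, the boundary conditions are the fixed curves $\gamma_{i,1}$. A solution has degree 1 over the interior of $P_*$ and degree 0 outside $P_*$, so it is a biholomorphism $P_p\to P_*$. There is exactly one such pair $(p,u)$. The linearization at $u$ is the $\overline\partial$-operator on vector fields tangent to the boundary. It is injective, and its cokernel is the tangent space of Teichm\"uller space, onto which the variations of $p$ map isomorphically. Hence $(p,u)$ is regular and $\nu=1$.
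\end{proof}

\begin{lem}\label{lem:stable}
There is a Hamiltonian isotopy of $\Sigma\times T^*S^1$ which displaces $\gamma_3\times S^1$ from $(\gamma_1\cup\gamma_2)\times S^1$.
\end{lem}

\begin{proof}
Let $\sigma_a$ be a Hamiltonian isotopy from $\gamma_3$ to $\gamma_3'$. Choose Morse functions $h_1,h_2$ on $S^1$ with disjoint critical sets. Choose $a:S^1\to[0,1]$ which is 0 near the critical points of $h_1$ and 1 near those of $h_2$. The Lagrangian suspension of $\theta\mapsto\sigma_{a(\theta)}(\gamma_3)$ is an exact torus. Scaling $a$ to 0 deforms it to $\gamma_3\times S^1$ through exact embedded tori.

For $c$ large, this torus misses $\gamma_i\times\operatorname{graph}(c\,dh_i)$ for both $i=1$ and $i=2$. Indeed, at an intersection point $c\,h_i'(\theta)$ is bounded, so $\theta$ is near a critical point of $h_i$, where $\sigma_{a(\theta)}(\gamma_3)$ misses $\gamma_i$. Scaling $c$ to 0 deforms the union of these two disjoint tori to $(\gamma_1\cup\gamma_2)\times S^1$. Exact isotopies of closed embedded Lagrangians extend to Hamiltonian isotopies, and the lemma follows.
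\end{proof}

\section{From surfaces to higher dimensions}\label{sec:bundle}
\subsection{A flat bundle}
Choose generators of $\pi_1(\Sigma)$ represented by $\gamma_1,\gamma_2,\gamma_3$, with product 1. Let $(V,\nabla)$ be the flat rank 2 bundle over $\Sigma$ on which they act by
\begin{equation}
\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-2&1\end{pmatrix},\qquad\begin{pmatrix}1&-2\\2&-3\end{pmatrix}.
\end{equation}
These matrices have the eigenvectors $(1,0)$, $(0,1)$, and $(1,1)$, with eigenvalues $1$, $1$, and $-1$. We obtain parallel line subbundles $\ell_i\subset V\vert_{\gamma_i}$, of which only $\ell_3$ is non-orientable. The holonomy group is congruent to the identity modulo 2, and the three eigenvectors are distinct modulo 2. Therefore:
\begin{equation}\label{eq:lines}
\text{no parallel transport takes a fiber of $\ell_i$ to a fiber of $\ell_j$, for $i\neq j$.}
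\end{equation}
When $\gamma_i$ moves by an isotopy, we carry $\ell_i$ along by parallel transport.

Let $\omega_V$ be a parallel area form on $V$, and choose a compatible fiberwise complex structure $J_V$. In a flat trivialization, $\lambda_V\equiv\frac12\omega_V(w,dw)$ is independent of the trivialization, so it is a global 1-form on $V$.

\begin{lem}\label{lem:vertical}
Let $S$ be a compact connected Riemann surface and $v:S\to\Sigma$ a smooth map. Suppose each boundary circle lies on one of the (possibly moving) curves $\gamma_i$, and at least two indices occur. Then the operator $\nabla^{0,1}$ on sections of $v^*V$ with boundary values in the lines $\ell_i$ is injective.
\end{lem}

\begin{proof}
If $\nabla^{0,1}w=0$, then
\begin{equation}
\frac12\int_S\abs{\nabla w}^2=\int_Sw^*d\lambda_V=\frac12\int_{\partial S}\omega_V(w,\nabla w)=0,
\end{equation}
because $w$ and its tangential derivative lie in the same line along $\partial S$. Hence $w$ is parallel, and it vanishes by \eqref{eq:lines}.
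\end{proof}

Let $\mu_V$ be the Maslov index of $(V;\ell_1,\ell_2,\ell_3)$ on $\beta_\Sigma$. It is odd, since exactly one $\ell_i$ is non-orientable, and it changes sign with $\omega_V$. Lemma \ref{lem:vertical} applies to $P_*$ for both signs of $\omega_V$, so both indices $-1\pm\mu_V$ are non-positive. Thus $\mu_V=\pm1$. \emph{We fix the sign of $\omega_V$ so that $\mu_V=1$.} For a pair of pants in the class $\beta_\Sigma$, the operator of Lemma \ref{lem:vertical} then has index 0 and is invertible.

We choose $J_V$ to be parallel outside the bands, and to depend only on $\theta$ over the bands (in a flat trivialization). Let $m\equiv n-1$, and define
\begin{equation}
E\equiv V^{\oplus m},\qquad\lambda_E\equiv\lambda_\Sigma+\lambda_V^{\oplus m},\qquad C_i\equiv\ell_i^{\oplus m}\subset E.
\end{equation}
In flat charts, $E$ is a symplectic product. Each $C_i$ is an exact Lagrangian $\bbR^m$-bundle over $\gamma_i$. These bundles are trivial, except that $C_3$ is non-orientable for $n$ even. We identify $\Sigma$ with the 0-section of $E$. By \eqref{eq:lines}, $C_i\cap C_j=\gamma_i\cap\gamma_j$, and this intersection is transverse. The Maslov index of $\beta_\Sigma$ in $E$ is
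\begin{equation}\label{eq:maslov}
-2+m\mu_V=n-3.
\end{equation}

Let $J_E$ be the sum of the horizontal lift of the complex structure of $\Sigma$ and of $J_V^{\oplus m}$. A map $u=(v,w)$ to $E$ is holomorphic exactly when $v$ is holomorphic and $\nabla^{0,1}w=0$. Fiberwise translations in flat charts preserve $d\lambda_E$ and $J_E$, so $E$ and the $C_i$ have bounded geometry. Let $N:E\to\bbR$ be the squared fiberwise norm.

\subsection{Lifting isotopies}
\begin{lem}\label{lem:separation}
For each $c>0$, the paths of length at most $c$ from $C_i$ to $C_j$, $i\neq j$, lie in a compact subset of $E$.
\end{lem}

\begin{proof}
The projection of such a path has length at most $c$, and the paths of length at most $c$ from $\gamma_i$ to $\gamma_j$ form a compact family. Trivialize $E$ by parallel transport along the projection. The fiber norms are then uniformly comparable and, by \eqref{eq:lines}, the fibers of $C_i$ and $C_j$ are uniformly transverse subspaces. The fiber coordinate passes from one to the other along a path of bounded length, so it is bounded.
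\end{proof}

Given a compactly supported Hamiltonian $H$ on $\Sigma$ and $\rho\geq1$, define
\begin{equation}\label{eq:cutoff}
H^\rho\equiv\vartheta(2-N/\rho^2)\,H
\end{equation}
on $E$. Its Hamiltonian vector field is bounded with all derivatives, uniformly in $\rho$. On $\{N\leq\rho^2\}$, it is the horizontal lift of the Hamiltonian vector field of $H$. We use the same cutoff for Hamiltonians on $\Sigma\times T^*S^1$, and for horizontal lifts of arbitrary compactly supported vector fields on $\Sigma$. Let $\Phi_a$ be the isotopy of $E$ obtained in this way from $\varphi_a$.

\begin{lem}\label{lem:lift}
For $\rho$ large, the following hold.
\begin{enumerate}
\item $\Phi_1(C_2)\cap C_3=\emptyset$.
\item A compactly supported smooth isotopy displaces $C_3$ from $C_1\cup C_2$.
\item A compactly supported Hamiltonian isotopy of $E\times T^*S^1$ displaces $C_3\times S^1$ from $(C_1\cup C_2)\times S^1$.
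\end{enumerate}
\end{lem}

\begin{proof}
Lift, respectively, $\varphi_a$, an isotopy pushing $\gamma_3$ far into its end, and the isotopy of Lemma \ref{lem:stable}. An intersection point at time 1 gives a flow line whose image in $E$ joins two different $C_i$ and has length bounded independently of $\rho$. By Lemma \ref{lem:separation}, this image lies in $\{N<\rho^2\}$ for $\rho$ large. The flow line then projects to a flow line of the original isotopy, which is a contradiction.
\end{proof}

\subsection{Local Floer theory and the count}
Let $\Sigma_0\subset\Sigma$ be a compact set containing the curves $\gamma_i$ and the projections of the supports of the three isotopies just used. Let $X_\rho\subset E$ be the part of $\{N\leq2\rho^2\}$ over $\Sigma_0$.

\begin{prop}\label{prop:local}
For $\rho$ large, there is a compact neighborhood $U\subset E$ of $X_\rho$ with the following property. Let $M$ be a Liouville manifold containing $U$ symplectically, with $J=J_E$ on $U$.
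\begin{enumerate}
\item Let $K_1,K_2,K_3\subset M$ be closed connected exact Lagrangians, pairwise disjoint outside $U$, with $K_i\cap U=C_i\cap U$. Suppose the image $\beta$ of $\beta_\Sigma$ has infinite order. Then, for $\Phi_{1,a}=\mathrm{Id}$ and $\Phi_{2,a}=\Phi_a$, Assumption \ref{assu:free} holds and $\nu=1$.
\item Let $L_0,L_1\subset M$ be closed exact Lagrangians which agree in $U$ with $C_1\cup C_2$ and $C_3$, respectively. Then the bigon in $\Sigma$ is the only non-constant Floer strip with an end in $U$ and with area at most that of the bigon. It is regular.
\end{enumerate}
\end{prop}

\begin{proof}
We take $U$ to be the $c_1$-neighborhood of $X_\rho$, where $c_1$ is a large constant independent of $\rho$.

Let $u$ be a solution or free solution for the standard profiles. We first show that it lies in a compact subset of $E$ which does not depend on $\rho$ or $M$. By \eqref{eq:energy} and \eqref{eq:cutoff}, its area is bounded independently of both. Since $u$ is non-constant, \eqref{eq:energy} also shows that $r_2>1$ and that $u$ meets $X_\rho$. By Lemma \ref{lem:separation}, there is a compact set $X\subset E$, independent of $\rho$, such that a unit ball centered outside $X$ meets at most one of
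\begin{equation}\label{eq:threesets}
C_1,\qquad\bigcup\nolimits_a\Phi_a(C_2),\qquad C_3.
\end{equation}

To deal with the moving boundary condition, we use Gromov's graph construction. Translate $q_2$ to the origin, so that $B_2$ becomes the Euclidean disk with diameter $[0,\tanh r_2]$. Let $\zeta'$ be the M\"obius coordinate $\zeta'=\varrho/(\zeta-\varrho)$, where $2\varrho=\tanh r_2$. It embeds $P_p$ in the unit disk and takes $\partial_2$ to the unit circle. Since $r_2>1$, all derivatives of $b_2$ in this coordinate are uniformly bounded. The graph $(\zeta',u)$ therefore maps $\partial_2$ to a totally real submanifold which, over $U$, has uniformly bounded geometry.

Consider the measure on $P_p$ given by the sum of the area forms of $u$ and $\zeta'$. Its total mass is uniformly bounded. Take a unit ball in $U$, centered at a point of $u(P_p)-X$. Its preimage has mass at least a uniform $\hbar>0$. This follows from monotonicity, applied to the graph if the ball meets the middle set in \eqref{eq:threesets}, and to $u$ otherwise. Hence the number of disjoint such balls is uniformly bounded. The image of $u$ is connected and meets $X_\rho$, so for $c_1$ large it lies in $U$ and has uniformly bounded diameter. It also meets the last two sets in \eqref{eq:threesets}. By Lemma \ref{lem:separation}, it lies in a compact set independent of $\rho$, as claimed.

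For $\rho$ large, the cutoff plays no role near this compact set. Thus $u=(v,w)$, where $v$ is a curve in $\Sigma$ with the boundary conditions of Proposition \ref{prop:surface}, and $w=0$ by Lemma \ref{lem:vertical}. Since $\beta$ has infinite order, $u$ has class $\beta$ exactly when $v$ has class $\beta_\Sigma$. So there are no free solutions, and the solutions in $M$ are precisely those in $\Sigma$.

Choose a small generic perturbation of the equation in $\Sigma$ and lift it horizontally. The nearby perturbed solutions still have $w=0$, by Lemma \ref{lem:vertical}. Their linearized operators are the direct sums of those in $\Sigma$ with $m$ invertible operators. Hence the two degrees agree, and (1) follows from Proposition \ref{prop:surface} and \eqref{eq:maslov}.

For (2), the same monotonicity argument, now with fixed boundary conditions, confines the strip to $U$. Its boundary lies on $C_2$ and $C_3$, and its vertical component decays at both ends. The proof of Lemma \ref{lem:vertical} shows that this component vanishes. In the universal cover of $\Sigma$, two lifts of $\gamma_2$ and $\gamma_3$ which meet do so in exactly two points and enclose exactly one bounded region, a lift of the bigon. So the strip is the Riemann map onto the bigon, which is regular in $\Sigma$. The vertical operator has constant transverse boundary conditions in a flat trivialization, so it has index 0. It is injective, hence invertible.
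\end{proof}

From now on, we fix $\rho$ and $U$ so that Lemma \ref{lem:lift} and Proposition \ref{prop:local} hold.

\subsection{Convexity}
The Lagrangian $C_3$ is not cylindrical at infinity for $\lambda_E$. We correct this by changing the primitive.

\begin{lem}\label{lem:convex}
There are a function $G$ on $E$, vanishing near $\Sigma$, and a compact domain $W\supset U$ with the following properties.
\begin{enumerate}
\item $W$ is a disk bundle over a compact pair of pants (with corners rounded), and $C_i\cap W$ is the disk bundle of $C_i$.
\item $(W,\lambda_E)$ is a Weinstein domain, and $(W,\lambda_E-s\,dG)$ is a Liouville domain for every $s\in[0,1]$.
\item $\lambda_E-dG$ vanishes on $C_i$ near $\partial W$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ be the horizontal lift of the Liouville field of $\Sigma$. By the choice of $J_V$, we have $dN(Z)=0$. The Liouville field $Z_E$ of $\lambda_E$ is the sum of $Z$ and half the fiberwise Euler field, so $dN(Z_E)=N$. On the ends of $\Sigma$, write $\lambda_\Sigma=h\,d\alpha$ with $\alpha$ an angular coordinate; then $dh(Z_E)=h$.

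Let $f_1=f_2=0$, and let $f_3$ be a primitive of $\lambda_\Sigma\vert_{\gamma_3}$. Then $\lambda_E\vert_{C_i}=df_i$. Choose a function $g$ on $E-\Sigma$ which
\begin{itemize}
\item equals $f_i$ on $C_i-\gamma_i$ and is invariant under fiberwise dilation;
\item is independent of $\xi$ over the bands and is $Z$-invariant over $\{h\gg0\}$.
\end{itemize}
Such a function can be built with a partition of unity. Indeed, the sets $C_i-\gamma_i$ are disjoint and lie over a compact set. Over a band they are graphs, which remain disjoint after forgetting $\xi$ by \eqref{eq:lines}. Put $G\equiv\vartheta(2N-1)g$, so that $\lambda_E-dG$ vanishes on $C_i\cap\{N\geq1\}$.

Let $X_G$ be the Hamiltonian vector field of $G$. Its horizontal part annihilates $N$: outside the bands $N$ is parallel, and over the bands this part is a multiple of $\partial_\xi$. Its vertical part is homogeneous of degree $-1$ where $N\geq1$. Together with $Z$-invariance at infinity, this shows that $dN(X_G)$ is bounded. On the ends, $dh(X_G)=\pm\partial_\alpha G$ is bounded for the same reasons. Hence, for $h_*$ and $N_*$ large, the Liouville field of $\lambda_E-s\,dG$ points outwards along both faces of
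\begin{equation}
W\equiv\{h\leq h_*,\;N\leq N_*\}.
\end{equation}
Finally, $Z_E$ is gradient-like for the sum of $N$ and a (Morse-Bott) Lyapunov function on $\Sigma$.
\end{proof}

We call $(W,\lambda_E-dG)$ the \emph{block}. From now on, $C_i$ denotes the compact Lagrangian $C_i\cap W$. The boundaries $\partial C_i$ are disjoint Legendrians in $\partial W$.

\section{Closed Lagrangians}\label{sec:proofs}
\subsection{Capping}
Let $Q'$ be a compact $n$-manifold whose boundary is identified with a Legendrian in the boundary of a Liouville domain. Attaching $D^*Q'$ along this Legendrian gives a Liouville domain whose Liouville form vanishes on $Q'$, and which deformation retracts onto the union of $Q'$ and the original domain. This operation is a sequence of Weinstein handle attachments, cf. \cite[Section 2]{EGL20}.

Take finitely many blocks. Let $L$ be a closed, possibly disconnected, $n$-manifold in which all of their pieces $C_i$ are disjointly embedded. Let $Q'\subset L$ be the complement of the interiors of these pieces. Attach $D^*Q'$ to the blocks, and let $M$ be the completion. We obtain an exact Lagrangian immersion $L\to M$ whose only double points are the two points of $C_2\cap C_3$ in each block. By Lemma \ref{lem:convex} and the invariance of completions under Liouville homotopy \cite[Proposition 11.8]{CE12}, $M$ is Weinstein. We call $(M,L)$ a \emph{capping}, and we choose $J$ equal to $J_E$ on each copy of $U$.

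The map $C_1\sqcup C_2\sqcup C_3\to W$ is homotopy equivalent to $\partial P_*\to P_*$. Hence, up to homotopy, $M$ is obtained from $L$ by attaching one pair of pants along its boundary for each block. In particular,
\begin{equation}\label{eq:homology}
H_*(M,L)\cong\bigoplus_{\text{blocks}}H_*(P_*,\partial P_*).
\end{equation}

\begin{prop}\label{prop:capping}
Let $(M,L)$ be a capping with $n\geq3$. Suppose the pieces $C_1,C_2,C_3$ of some block lie in three distinct components $K_1,K_2,K_3$ of $L$. Suppose these components are embedded, no two of them enter a common second block, and $\chi(K_1)$ and $\chi(K_2)$ are even. Then
\begin{equation}
I(K_1,K_3)=I(K_2,K_3)=0\quad\text{and}\quad I(K_1\cup K_2,K_3)=2.
\end{equation}
\end{prop}

\begin{proof}
We have $K_1\cap K_2=K_1\cap K_3=\emptyset$ and $\abs{K_2\cap K_3}=2$. Lemma \ref{lem:lift}(1) displaces $K_2$ from $K_3$. The class $\beta$ has infinite order by \eqref{eq:homology}, so Proposition \ref{prop:local}(1) gives Assumption \ref{assu:free} and $\nu=1$.

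It remains to check the two hypotheses of Theorem \ref{thm:obstruction}. Since $n\geq3$, \eqref{eq:homology} gives $H_n(M,L;\bbZ/2)=0$. Therefore $H_{n-1}(L;\bbZ/2)\to H_{n-1}(M;\bbZ/2)$ is injective, which gives the first hypothesis. Moreover, $H_n(M;\bbZ/2)$ is spanned by the components of $L$. Two distinct components meet in an even number of transverse points, and the self-intersection number of $K_i$ is $\chi(K_i)$ modulo 2. This gives the second hypothesis.
\end{proof}

\subsection{Proof of main results}
\begin{proof}[Proof of Theorem \ref{thm:link}]
Use one block. Embed $C_1$ and $C_2$ in two copies of $S^n$. For $n$ odd, embed $C_3$ in a third copy of $S^n$. For $n$ even, embed it in $\bbR P^n$ as a tubular neighborhood of a projective line. Proposition \ref{prop:capping} applies to this capping. By van Kampen's theorem, $\pi_1(M)$ is generated by $\gamma_1$ and $\gamma_2$, and these loops are contractible in $K_1$ and $K_2$.
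\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k$ blocks $W_1,\ldots,W_k$. Embed their $2k$ pieces $C_1$ and $C_2$ disjointly in $Q_0$. Embed their $k$ pieces $C_3$ disjointly in $Q_1$, as neighborhoods of orientation-reversing loops if $n$ is even. The complements $Q_0'$ and $Q_1'$ are connected, since $n\geq3$. Let $M$ be the resulting capping, and let $L_i$ be the image of $Q_i$. Each $L_i$ is embedded and exact, and $L_0\cap L_1$ consists of two transverse points in each block.

We may choose the primitives on $L_0$ and $L_1$ to be $f_i-G$ on each piece $C_i$ and zero elsewhere. The actions of the intersection points are then the same in every block, so every non-constant Floer strip has the area of the bigon. Part (1) now follows from Proposition \ref{prop:local}(2). Parts (2) and (3) follow by applying Lemma \ref{lem:lift} in each block.

For part (4), we must show $\abs{L_0\cap\phi(L_1)}\geq2k$ for every $\phi\in\Ham_c(M)$. Let $\Gamma$ be the graph with vertices $W_1,\ldots,W_k,Q_0',Q_1'$ and one edge for each Legendrian $\partial C_i$. There is a natural map $M\to\Gamma$. Free groups are residually finite, so $\Gamma$ has a finite regular cover $\widetilde\Gamma$ with no cycle of length at most 4. Let $\widetilde M\to M$ be the induced cover. It is again a capping. Each component of the preimage of $L_i$ is a copy of $Q_i$, and corresponds to a vertex of $\widetilde\Gamma$ over $Q_i'$ together with its adjacent edges.

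For each $j$, choose a lift $\widetilde W_j$ of $W_j$. Let $K_{1,j},K_{2,j},K_{3,j}$ be the lifted components which contain its pieces $C_1,C_2,C_3$. They are distinct because $\widetilde\Gamma$ has no 2-cycles, and no two of them enter a common second block because $\widetilde\Gamma$ has no 4-cycles. Also, $\chi(Q_0)$ is even, by assumption for $n$ even and automatically for $n$ odd. Lift a Hamiltonian isotopy generating $\phi$, and let $\widetilde\phi$ be its time-one map. By Proposition \ref{prop:capping}, the set
\begin{equation}
S_j\equiv(K_{1,j}\cup K_{2,j})\cap\widetilde\phi(K_{3,j})
\end{equation}
has at least two points.

We claim that the projection $S_1\sqcup\cdots\sqcup S_k\to L_0\cap\phi(L_1)$ is injective. Suppose a deck transformation takes a point of $S_j$ to a point of $S_{j'}$. Each of these points lies on a unique lift of $L_0$ and on the image under $\widetilde\phi$ of a unique lift of $L_1$. It therefore determines two vertices of $\widetilde\Gamma$, whose unique common neighbor is $\widetilde W_j$ resp. $\widetilde W_{j'}$. The deck transformation commutes with $\widetilde\phi$, so it takes $\widetilde W_j$ to $\widetilde W_{j'}$. Hence $j=j'$ and the deck transformation is the identity. This proves the claim and the theorem.
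\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:framed}]
Apply Theorem \ref{thm:main} with $Q_0=Q_1=S^3$. For a framed brane structure in the sense of \cite{Bla24}, it suffices to give a section of the Lagrangian Grassmannian bundle of $TM$, together with homotopies from its restrictions to the $TL_i$. Up to homotopy, $M$ is obtained from $L_0\sqcup L_1$ by attaching $k$ pairs of pants. The only obstruction to extending the section $TL_0\sqcup TL_1$ over one of them lies in
\begin{equation}
H^2\big(P_*,\partial P_*;\pi_1(U(3)/O(3))\big)\cong\bbZ,
\end{equation}
and it is the Maslov index. This is $n-3=0$ by \eqref{eq:maslov}, so a framed brane structure exists.

For any framed brane structure, the Floer homotopy type is a finite spectrum whose integral homology is computed by the Floer complex. By part (1) of Theorem \ref{thm:main}, the differential is $x_j\mapsto\pm y_j$. The homology vanishes, so the spectrum is contractible.
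\end{proof}

\end{document}
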